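\documentclass[a4paper,leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thmIntr}{Theorem}
\newtheorem{corIntr}[thmIntr]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[lem]{Example}
\newtheorem{setup}[lem]{Set-up}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Jac}{Jac}

\title{On the number of moduli of curves in a Hodge generic abelian variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a complex abelian variety of dimension $q\ge 2$ with Mumford--Tate group $\mathrm{GSp}_{2q}$. We prove that the number of moduli of curves of geometric genus $g$ in $A$ is bounded in terms of the ratio $\lambda=g/q$ alone. The bound is $O(\lambda^2\log^2 (2\lambda))$, and it is optimal up to the logarithmic factor. We also find, in every genus, the sharp bound on the dimension of the locus of curves admitting a non-constant map to such an $A$.
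\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the number of moduli of curves of given genus lying in a fixed complex abelian variety $A$ of dimension $q\ge 2$. Following Lam, Moretti and Passeri \cite{LMP}, we consider the loci
\begin{align*}
M_{g,A}&:=\{[C]\in\mathcal M_g \mid \text{there is a non-constant map } C\to A\},\\
M^{bir}_{g,A}&:=\{[C]\in\mathcal M_g \mid \text{some map } C\to A \text{ is birational onto its image}\}.
\end{align*}
Each is a countable union of irreducible constructible sets, and its dimension is the largest of their dimensions. For curves generating $A$, the estimates of \cite{LMP} give at best $\dim M^{bir}_{g,A}\le g-q$. For curves of genus $10q$, say, this leaves room for $9q$ moduli.

We call $A$ \emph{Hodge generic} if its Mumford--Tate group is $\mathrm{GSp}_{2q}$. This is much weaker than being very general in moduli. For instance, a very general hyperelliptic Jacobian is Hodge generic \cite{AC}. So is every $A$ with $\mathrm{End}(A)=\mathbb Z$, provided $2q$ is neither an $n$-th power nor equal to $\binom{2n}{n}$ for an odd $n\ge 3$ \cite[Proposition 4.7]{Pink}; this covers all odd $q$. Our main result shows that on such varieties the number of moduli of curves of genus $10q$ is bounded independently of $q$.

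\begin{thmIntr}\label{main}
There is an absolute constant $c$ such that, for every Hodge generic abelian variety $A$ of dimension $q\ge2$ and every $g\ge q$,
\[
\dim M^{bir}_{g,A}\le c\,\Big(\frac gq\Big)^2\log^2\Big(\frac{2g}{q}\Big).
\]
\end{thmIntr}

In other words, a curve moving in $A$ with $k\ge 2$ moduli has genus at least of the order of $q\sqrt k/\log k$, whereas the known bound was $q+k$. Only the logarithm can be improved: for $1\le j\le q$, a hyperelliptic Jacobian contains a family of curves of genus at most $4jq$ with $j(j+3)/2$ moduli (Example \ref{hyp}).

When $g$ is close to $2q$, a second argument gives an exact bound.

\begin{thmIntr}\label{linear}
Let $A$ be Hodge generic of dimension $q\ge 2$. Then
\[
\dim M^{bir}_{g,A}\le \max\{0,\ g-2q+2\}.
\]
\end{thmIntr}

The table compares these results with the earlier bound.

\begin{center}
\begin{tabular}{|c||c|c|c|}
\hline
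\multicolumn{4}{|c|}{Upper bounds for $\dim M^{bir}_{g,A}$, with $A$ Hodge generic of dimension $q$}\\
\hline
genus $g$ & \cite{LMP}, at best & this paper & optimal?\\
\hline
$g\le 2q-2$ & $g-q$ & $0$ & the curves are rigid\\
$2q-1$ & $q-1$ & $1$ & yes\\
$2q$ & $q$ & $2$ & yes\\
$\lambda q$, with $2\le\lambda\le q$ & $(\lambda-1)q$ & $O(\lambda^2\log^2\lambda)$ & the exponent $2$ is\\
\hline
\end{tabular}
\end{center}

Suppose now that $A$ is an isogeny factor of all the Jacobians in a family of curves. The resulting maps to $A$ need not be birational. By Theorem \ref{main}, all but $c\lambda^2\log^2(2\lambda)$ of the moduli come from moving the branch points of a cover. We obtain the following.

\begin{corIntr}\label{cor}
Let $A$ be Hodge generic of dimension $q\ge2$, and put $\lambda=g/q$.
\begin{enumerate}
\item We have
\[
\dim M_{g,A}\le
\begin{cases}
0 & \text{if } g\le 2q-2,\\
1 & \text{if } g=2q-1,\\
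2g-4q+2 & \text{if } g\ge 2q.
\end{cases}
\]
For each $q$ and each $g\ge 2q-1$, the bound is attained by some Hodge generic $A$. For $g>2q$ it is attained only by double covers of a genus $q$ curve whose Jacobian is isogenous to $A$.
\item Let $h$ be the least geometric genus of a curve in $A$. For $g\ge 2h-1$,
\[
0\le \dim M_{g,A}-(2g-4h+2)\le c\lambda^2\log^2(2\lambda).
\]
\end{enumerate}
\end{corIntr}

For arbitrary $A$ and non-degenerate maps, the theorems of \cite{LMP} yield the bound $2g-4q+2$ when $g\ge 3q-2$. The last corollary in the introduction of \cite{LMP} states it for all $g>2q-2$. That range does not follow from the theorems proved there, and the statement fails for $g=2q-1$ by Example \ref{hyp}.

\subsection{Motivations}
The number of parameters of curves on an abelian variety was estimated by Ciliberto, van der Geer and Teixidor i Bigas \cite{CGT}, by Marcucci \cite[Proposition 5.2]{Ma}, and then in \cite{LMP}. These estimates count sections of the normal sheaf, and they are linear in $g$.

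The one-parameter case is Xiao's problem on the relative irregularity $q$ of a non-isotrivial fibred surface of genus $g$. Xiao proved $q\le(5g+1)/6$ in general \cite{X1} and $g\ge 2q-1$ over $\PP^1$ \cite{X2}. He conjectured the second inequality over any base. Pirola \cite{P} proved it when the Abel--Jacobi map from the base to the primitive intermediate Jacobian of the fixed part is constant. This is automatic for a Hodge generic fixed part, so the case $g\le2q-2$ of Theorem \ref{linear} and Corollary \ref{cor} is due to him. Pirola \cite{P} and Albano--Pirola \cite{AP} also found examples with $g=2q-2$. The modified conjecture $g\ge 2q-2$ was proved for fibres of maximal Clifford index by Barja, Gonz\'alez-Alonso and Naranjo \cite{BGN}.

Theorems \ref{main} and \ref{linear} describe what Xiao's inequality becomes over a base of any dimension. Both are false without some hypothesis on $A$ (Section \ref{examples}). We do not settle the modified conjecture, whose remaining cases concern special $A$.

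\textbf{Proofs.} As in \cite{LMP}, we obtain holomorphic forms on a curve by contracting forms on $A$ with directions in the base. These are the adjoint forms of Collino--Pirola \cite{CP} and Pirola--Zucconi \cite{PZ}. Pirola's use of $H^3(A)$ extends to all degrees, and it controls the component of an adjoint form along $H^0(\Omega^1_A)$ (Lemma \ref{hodge}).

The main new step is Proposition \ref{rank}. It bounds the dimension of the variety swept out by the curves through $s$ fixed points. We organize the adjoint forms of all degrees into a module over an exterior algebra. Lemma \ref{hodge} produces a large quotient of this module. A count of leading monomials, modelled on the local LYM inequality for set systems \cite{Bo}, shows that the quotient forces the module to grow steadily with the degree. The top degree part lies in $H^0(\omega_C)$, so the number of degrees is bounded. Proposition \ref{volume} then bounds the number of points through which the curves can pass, by the classical method of expanding canonical forms along a curve with positive normal bundle.

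Theorem \ref{main} is proved in Section \ref{sec:main}, Theorem \ref{linear} in Section \ref{sec:linear}, and Corollary \ref{cor} in Section \ref{sec:cor}.

\section{Moduli of curves moving in a Hodge generic abelian variety}\label{sec:main}

Throughout, $A$ is Hodge generic of dimension $q\ge2$ unless we say otherwise. Thus $\mathrm{End}(A)=\mathbb Z$, every curve generates $A$, and $H^1(A,\Q)$ has only one polarization up to scalars. The primitive parts of the exterior powers of the standard representation of $\mathrm{Sp}_{2q}$ are irreducible. Hence, for $j\le q$, the primitive cohomology $P^j\subset H^j(A,\Q)$ is an irreducible Hodge structure, and its complexification contains $H^{j,0}(A)\neq0$. For $j>q$ we have $P^j=0$.

We write $\lambda=g/q\ge1$ and $\ell=\log(2\lambda)$. All implied constants are absolute.

\subsection{Preliminaries}

We begin with a standard fact about random subsets. All random choices are uniform.

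\begin{lem}\label{variance}
Let $1\le d\le j\le m$, and let $\cF$ be a family of $d$-subsets of $\{1,\dots,m\}$. For a $j$-subset $J$, let $p(J)$ be the proportion of its $d$-subsets that lie in $\cF$. Then $\mathrm{Var}(p)\le d/(4j)$.
\end{lem}

\begin{proof}
Let $\mathsf A_i$ be the averaging operator from functions on $(i-1)$-sets to functions on $i$-sets. We claim that $\|\mathsf A_if\|^2\le\frac{i-1}{i}\|f\|^2$ if $f$ has mean zero. This is trivial for $i=1$. For $i\ge2$,
\[
\|\mathsf A_if\|^2=\tfrac1i\|f\|^2+\tfrac{i-1}{i}\,\mathbb E[f(S)f(S')],
\]
where $S,S'$ are distinct $(i-1)$-subsets of a random $i$-set. Given $S_0=S\cap S'$, the sets $S$ and $S'$ are drawn without replacement among the $(i-1)$-sets containing $S_0$. So the conditional expectation of $f(S)f(S')$ is at most $(\mathsf A_{i-1}^*f)(S_0)^2$. By induction $\mathbb E[f(S)f(S')]\le\frac{i-2}{i-1}\|f\|^2$, which proves the claim.

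Now $p=\mathsf A_j\cdots\mathsf A_{d+1}\mathbf 1_{\cF}$ and $\mathrm{Var}(\mathbf 1_{\cF})\le 1/4$. The lemma follows.
\end{proof}

\begin{setup}\label{setup}
Assume that $M^{bir}_{g,A}$ is non-empty, of dimension $k$. There is a smooth projective family of genus $g$ curves over a smooth irreducible quasi-projective variety $B_0$ of dimension $k$, with $B_0\to\mathcal M_g$ quasi-finite, and with a map to $A$ that sends each fibre birationally onto its image. Adding all translates, we get
\[
f:\cC\to B=B_0\times A,\qquad \Phi:\cC\to A.
\]
A curve of genus $g\ge2$ in $A$ has finite stabilizer. So only finitely many fibres of $f$ have a given image.

Fix a general $b\in B$ and put $C=C_b$, $T=T_bB$ and $E=\Omega^1_{\cC}|_C$. We have an exact sequence
\[
0\to T^\vee\otimes\mathcal O_C\to E\to\omega_C\to0.
\]
We regard $W=H^0(\Omega^1_A)$ as a space of sections of $E$, and also as a $q$-dimensional subspace of $H^0(\omega_C)$. Orthogonality in $H^0(\omega_C)$ refers to the Hermitian form $i\int_Cw\wedge\overline{w'}$. For a section $\alpha$ of $\ext^{j+1}E$, we denote by
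\[
[\alpha]\in\ext^jT^\vee\otimes H^0(\omega_C)
\]
its natural image, normalized by $[\tau\wedge w]=\tau\otimes w$ for $\tau\in\ext^jT^\vee$.

For a general $x\in C$, let $W(-x)\subset W$ be the hyperplane of forms vanishing at $x$ as sections of $\omega_C$. Their values in $E_x$ lie in $T^\vee$. The transpose of this evaluation is the normal displacement
\[
\nu_x:T\to W(-x)^\vee=T_0A/d\Phi(T_xC).
\]
For $s\ge0$ and general $x,x_1,\dots,x_s\in C$, let $r_s$ be the rank of $\nu_x$ on $\bigcap_{i=1}^s\ker\nu_{x_i}$.
\end{setup}

The sequence $(r_s)$ is non-increasing. Because of the translations, $r_0=q-1$. The space $\bigcap_{i=1}^s\ker\nu_{x_i}$ is identified with the kernel of the differential of the evaluation map $\cC^s_B\to A^s$ at $(b,x_1,\dots,x_s)$. This map is generically finite for large $s$, since two distinct irreducible curves of bounded degree have a bounded number of common points. Therefore
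\begin{equation}\label{sum}
\bigcap_x\ker\nu_x=0\qquad\text{and}\qquad k+1=\sum_{s\ge1}r_s .
\end{equation}

\begin{lem}\label{hodge}
Let $W=U\oplus W'$ be an orthogonal decomposition. Let $\pi$ be the orthogonal projection of $H^0(\omega_C)$ onto $W'$.
\begin{enumerate}
\item If $w_1,w_2\in U$, then $\pi[w_1\wedge w_2]=0$.
\item There is a graded linear map $\sigma:\ext U\to\ext T^\vee$ with $\sigma(1)=1$ such that
\[
\pi[\eta\wedge w]=\sigma(\eta)\otimes w\qquad\text{for all }\eta\in\ext U,\ w\in W'.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Choose smooth projective compactifications $\overline\cC$ and $\overline B$ to which $f$ and $\Phi$ extend. For $j\ge1$, the map
\[
f_*\Phi^*:H^{j+1}(A,\Q)\to H^{j-1}(\overline B,\Q)
\]
is a morphism of Hodge structures of type $(-1,-1)$. It kills $H^{j+1,0}(A)$, and so it kills $P^{j+1}$.

Let $\beta$ be a translation invariant primitive form of type $(j,1)$ on $A$. Then $f_*\Phi^*\beta$ is a closed current of type $(j-1,0)$ on $\overline B$, that is, a holomorphic form. Its class is zero, so it vanishes identically. For $\beta=\alpha\wedge\overline{w'}$ with $\alpha\in\ext^jW$ and $w'\in W$, its value at $b$ is $\pm\int_C[\alpha]\wedge\overline{w'}$.

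By the uniqueness of the polarization, our Hermitian form on $W$ is proportional to the one given by the flat K\"ahler metric of $A$. Hence $w_1\wedge\dots\wedge w_j\wedge\overline{w'}$ is primitive whenever $w'$ is orthogonal to all the $w_i$. In that case $[w_1\wedge\dots\wedge w_j]$ is orthogonal to $w'$.

This proves (1). It also shows that, for fixed $\eta\in\ext U$, each coefficient of $w\mapsto\pi[\eta\wedge w]$ is an endomorphism of $W'$ preserving every line. Such an endomorphism is a scalar, and (2) follows.
\end{proof}

\subsection{The variety swept out by the curves through fixed points}

\begin{prop}\label{rank}
For $1\le s\le\lambda$ we have $r_s=O(\lambda^2\ell/s)$.
\end{prop}

\begin{proof}
Put
\[
d_0=\lceil\log_2\lambda\rceil+10,\qquad l=\lceil32\lambda/s\rceil,\qquad d=ld_0,\qquad r=\lceil64d\lambda\rceil,\qquad m=r+1.
\]
Then $l\le33\lambda/s$ and $m+s=O(\lambda^2\ell/s)$. We assume that $r_s\ge2(m+s)$ and derive a contradiction.

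\smallskip
\emph{Step 1: choice of directions.} Take general points $x_0,\dots,x_s\in C$ and a general subspace $U\subset W$ of dimension $m+s$. Since $r_s<q$, its orthogonal complement $W'$ in $W$ has dimension at least $q/2$.

For each $i$, the map $\nu_{x_i}$ has rank $r_s$ on $\bigcap_{i'\ne i}\ker\nu_{x_{i'}}$. As $U$ is general, this intersection surjects onto $U(-x_i)^\vee$. Thus
\[
T\to\bigoplus_{i=0}^sU(-x_i)^\vee
\]
is surjective.

Choose signs $\varepsilon_{ia}=\pm1$ for $0\le i\le s$ and $1\le a\le r$. For a $d_0$-subset $J$ of $\{1,\dots,r\}$, call the pair $(i,J)$ \emph{separated} if $(\varepsilon_{ia})_{a\in J}\ne(\varepsilon_{i'a})_{a\in J}$ for all $i'\neq i$. With random signs, a given pair fails to be separated with probability at most $s2^{-d_0}$. So we may fix signs for which the proportion of separated pairs is at least $1-s2^{-d_0}$.

Pick independent forms $w_1,\dots,w_r\in\bigcap_iU(-x_i)$. By the surjectivity above, there are $\xi_1,\dots,\xi_r\in T$ with
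\[
\langle\nu_{x_i}(\xi_{a'}),w_a\rangle=
\begin{cases}\varepsilon_{ia}&\text{if }a=a',\\0&\text{otherwise.}\end{cases}
\]
They form a basis of a subspace $T'\subset T$; let $\tau_1,\dots,\tau_r$ be the dual basis. Let $E'$ be the push-out of $E$ along $T^\vee\to T'^\vee$. It is a vector bundle of rank $m$ with determinant $\omega_C$. It is generically generated by $V=T'^\vee\oplus U$, and
\begin{equation}\label{signs}
w_a=\varepsilon_{ia}\tau_a\quad\text{in }E'_{x_i}.
\end{equation}

We shall use leading terms at a general point $x\in C$. Fix a local coordinate $z$ centred at $x$ and a local frame $e_1,\dots,e_m$ of $E'$. The \emph{leading term} of a non-zero section of $\ext^jE'$ is the monomial $z^ne_J$ occurring in it with $n$ least and, for that $n$, with $J$ lexicographically first. The dimension of a space of sections equals the number of its leading terms. If two sections have leading terms $z^ne_J$ and $z^{n'}e_{J'}$ with $J\cap J'=\emptyset$, their product has leading term $z^{n+n'}e_{J\cup J'}$.

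\smallskip
\emph{Step 2: forms of degree $d$ separate many points.} Take general points $y_1,\dots,y_n,x\in C$, and consider the elements of $\ext^jV$ that vanish at all the $y_i$ as sections of $\ext^jE'$. Write $\delta_j(n)\binom mj$ for the codimension in $\ext^jE'_x$ of the space of their values. The function $\delta_j$ is non-decreasing. The evaluation of $\ext^jV$ at $N$ general points has rank
\begin{equation}\label{evaluation}
\binom mj\sum_{n=0}^{N-1}\big(1-\delta_j(n)\big).
\end{equation}
Moreover, if $j+j'\le m$, then
\begin{equation}\label{subadditive}
\delta_{j+j'}(n+n')\le\delta_j(n)+\delta_{j'}(n').
\end{equation}
Indeed, split a random $(j+j')$-set at random into parts $J,J'$ of sizes $j,j'$. With probability at least $1-\delta_j(n)-\delta_{j'}(n')$, the monomial $e_J$ is the leading term of an element vanishing at the first $n$ points, and $e_{J'}$ is the leading term of an element vanishing at the other $n'$. Their product vanishes at all the points and has leading term $e_{J\cup J'}$.

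Let $(i,J)$ be separated. By \eqref{signs}, the form $\bigwedge_{a\in J}(\tau_a+\varepsilon_{ia}w_a)$ has value $2^{d_0}\tau_J$ at $x_i$ and vanishes at every other $x_{i'}$. So the evaluation of $\ext^{d_0}V$ at $x_0,\dots,x_s$ has rank at least
\[
(s+1)(1-s2^{-d_0})\binom r{d_0}\ \ge\ (s+1)\Big(1-s2^{-d_0}-\frac{d_0}m\Big)\binom m{d_0}.
\]
By semicontinuity the same holds at $s+1$ general points. At least half of the integers $n\in[0,s]$ satisfy $n\ge\lceil s/2\rceil$, so \eqref{evaluation} gives
\[
\delta_{d_0}(\lceil s/2\rceil)\le2\big(s2^{-d_0}+d_0/m\big).
\]
Put $N=l\lceil s/2\rceil$, so that $N\ge16\lambda$. By \eqref{subadditive},
\[
\delta_d(N)\le66\lambda\,2^{-d_0}+2d/m\le1/4.
\]
Hence the evaluation of $\ext^dV$ at $N$ general points has rank at least $\frac34N\binom md$.

\smallskip
\emph{Step 3: the module of adjoint forms.} Restrict the values of the map $\sigma$ of Lemma \ref{hodge} to $T'$. Extend it to $\sigma:\ext V\to\ext T'^\vee$ by $\sigma(\tau\wedge\eta)=\tau\wedge\sigma(\eta)$ for $\tau\in\ext T'^\vee$ and $\eta\in\ext U$. The identity $\pi[\eta\wedge w]=\sigma(\eta)\otimes w$ then holds for all $\eta\in\ext V$ and $w\in W'$. Define
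\[
I=\{\eta\in\ext V\mid\sigma(\zeta\wedge\eta)=0\text{ for all }\zeta\in\ext V\}.
\]
This is a homogeneous ideal, and $I\cap\ext T'^\vee=0$.

Let $M=\bigoplus_j M_j$ be the image of $\ext V\otimes W'$ in $H^0(\ext E')$. Let $(w'_a)$ be a basis of $W'$, and suppose that $\sum\eta_a\wedge w'_a=0$ in $M$. Multiplying by $\zeta$ and applying $\pi[\,\cdot\,]$, we see that every $\eta_a$ lies in $I$. So there are well defined surjections
\begin{equation}\label{quotient}
(M/IM)_{j+1}\longrightarrow(\ext V/I)_j\otimes W'.
\end{equation}
We draw two consequences. First, since $I\cap\ext T'^\vee=0$,
\begin{equation}\label{gain}
\dim(M/IM)_j\ge\frac q2\binom{m-1}{j-1}\ge\frac q4\binom mj\qquad\text{for }\ \frac m2\le j\le m.
\end{equation}
Second, since $r\le g$,
\[
\dim M_{d+1}\le h^0(\ext^{d+1}E')\le\binom r{d+1}+g\binom rd\le2g\binom md.
\]
So \eqref{quotient} shows that $I_d$ has codimension at most $4\lambda\binom md\le\frac14N\binom md$ in $\ext^dV$. By Step 2, the evaluation of $I_d$ at $N$ general points has rank at least $\frac12N\binom md$. Its evaluation at one general point $x$ therefore has rank at least $\frac12\binom md$.

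Let $\cF$ be the family of $d$-sets $S$ such that $z^0e_S$ is the leading term at $x$ of an element of $I_d$. We have shown that $\cF$ contains at least half of all $d$-sets.

\smallskip
\emph{Step 4: counting leading terms.} For $J\subset\{1,\dots,m\}$, let $\mu(J)$ be the number of $n$ such that $z^ne_J$ is a leading term of $M$. Define $\mu'(J)$ in the same way for $IM$, and put $\gamma=\mu-\mu'$.

The map $V\to E'_x$ is onto and $VM\subset M$, so $\mu$ is non-decreasing under inclusion. Hence
\[
0\le\gamma(J)\le\mu(J)\le\dim M_m\le h^0(\omega_C)=g.
\]
If $S\subset J$ and $S\in\cF$, multiplication by the corresponding element of $I_d$ gives $\mu'(J)\ge\mu(J\setminus S)$. Equivalently,
\begin{equation}\label{increment}
\mu(J)-\mu(J\setminus S)\ge\gamma(J).
\end{equation}

Let $\mu_j$ be the mean of $\mu$ over $j$-sets. Fix $j\ge m/2$, and let $p(J)$ be as in Lemma \ref{variance}. The mean of $p$ is at least $1/2$. By that lemma and Chebyshev's inequality, $p(J)<1/4$ with probability at most $4d/j\le8d/m$. By \eqref{gain}, the mean of $\gamma$ over $j$-sets is at least $q/4$. We now average over all pairs $S\subset J$, using \eqref{increment} when $S\in\cF$ and monotonicity otherwise. This gives
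\[
\mu_j-\mu_{j-d}\ \ge\ \mathbb E[\gamma\,p]\ \ge\ \frac14\Big(\frac q4-\frac{8d}m\,g\Big)=\frac q{16}-\frac{2dg}m.
\]
The right hand side is positive, because $m>64d\lambda$. Add these inequalities for $j=m,m-d,m-2d,\dots$ as long as $j\ge m/2$. There are at least $m/(2d)$ of them, so
\[
g\ \ge\ \frac m{2d}\Big(\frac q{16}-\frac{2dg}m\Big)=\frac{mq}{32d}-g.
\]
Thus $m\le64d\lambda$, a contradiction.
\end{proof}

\subsection{The number of points through which the curves pass}

\begin{prop}\label{volume}
Suppose that $r_j=r_{j+1}=r\ge1$. For $1\le i\le r$, let $n_i\ge1$ be the largest $n$ such that $r_{j+n}\ge i$. Then
\[
n_1n_2\cdots n_r\le(11\lambda)^{r+1}.
\]
\end{prop}

\begin{proof}
Let $B'$ be a component of a general fibre of $\cC^j_B\to A^j$, and let $\cC'\to B'$ be the induced family. We may assume that $C$ is its general member. The tangent space of $B'$ is then $T_j=\bigcap_{i=1}^j\ker\nu_{x_i}$, and $\Phi(\cC')$ has dimension $r+1$. Let $Y$ be a projective resolution of its closure.

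The pull-back $P^{r+1}\to H^{r+1}(Y,\Q)$ is non-zero on holomorphic forms. By irreducibility it is injective, and so
\begin{equation}\label{lower}
h^0(\omega_Y)\ge\binom q{r+1}.
\end{equation}

The indeterminacy locus of $\cC'\dashrightarrow Y$ has codimension at least two, so it misses $C$. We get a map $\phi:C\to Y$, birational onto its image. Let $\cN$ be the quotient of $\phi^*T_Y$ by the saturation of $T_C$. It is a vector bundle of rank $r$, and $\phi^*\omega_Y\subset\omega_C\otimes\det\cN^\vee$. Each $\xi\in T_j$ gives a section of $\cN$, whose value at a general point $x$ is identified with $\nu_x(\xi)$.

The sections obtained in this way that vanish at $n_i$ general points span a subsheaf of rank $r_{j+n_i}\ge i$. So we can successively choose $r$ generically independent sections of $\cN$, the $i$-th of which vanishes at $n_i$ points. Saturating the flag they span, we get a filtration of $\cN$ whose quotients are line bundles $L_i$ with $\deg L_i\ge n_i$.

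Filter $H^0(\omega_Y)$ by the order of vanishing at the generic point of $\phi(C)$. A section of order $a$ has multiplicity at least $a$ at every point of $\phi(C)$. Its term of order $a$ is thus a non-zero section of $\phi^*(\omega_Y\otimes\mathrm{Sym}^a\Omega^1_Y)$. This section lies in the subbundle $\phi^*\omega_Y\otimes\mathrm{Sym}^a\cN^\vee$ generically, and hence everywhere. It follows that
\[
h^0(\omega_Y)\le\sum_{a\ge0}h^0(\phi^*\omega_Y\otimes\mathrm{Sym}^a\cN^\vee)
\le\sum_{a_1,\dots,a_r\ge1}h^0\big(\omega_C\otimes L_1^{-a_1}\otimes\dots\otimes L_r^{-a_r}\big).
\]
Each term on the right is at most $g$, and it vanishes unless $\sum a_in_i\le2g$. The number of such tuples of positive integers is at most the volume $(2g)^r/(r!\prod n_i)$ of the corresponding simplex. Using \eqref{lower} and $\binom q{r+1}\ge\big(\frac q{r+1}\big)^{r+1}$, we conclude that
\[
\prod n_i\le2^r\,\frac{(r+1)^{r+1}}{r!}\,\lambda^{r+1}\le2^r(r+1)e^{r+1}\lambda^{r+1}\le(11\lambda)^{r+1}.\qedhere
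\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We estimate the sum in \eqref{sum}. Put $s_0=\lfloor\lambda\rfloor$ and $R=r_{s_0}$. By Proposition \ref{rank},
\[
\sum_{s=1}^{s_0}r_s=O(\lambda^2\ell^2)\qquad\text{and}\qquad R=O(\lambda\ell).
\]
For $i\ge1$, let $t_i$ be the number of $s\ge s_0$ with $r_s\ge i$. The sequence $(t_i)$ is non-increasing and vanishes for $i>R$. Moreover $\sum_{s\ge s_0}r_s=\sum_it_i$. We claim that, for every $a\ge1$,
\begin{equation}\label{dyadic}
t_a-t_{2a}\le\max\big\{4a,\ 4e(11\lambda)^{1+1/a}\big\}.
\end{equation}

Let $\theta=(t_a-t_{2a})/(2a)$; we may assume that $\theta\ge2$. Choose $r\in\{0,\dots,2a-1\}$ minimizing $t_{r+1}+\theta r$. At $2a-1$ this function equals $t_a-\theta$, while at integers less than $a$ it is at least $t_a$. So $r\ge a$. By minimality,
\[
t_i-t_{r+1}\ge\theta(r+1-i)\qquad\text{for }1\le i\le r.
\]
In particular $t_r\ge t_{r+1}+2$. Proposition \ref{volume} therefore applies to $j=s_0+t_{r+1}$, with
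\[
n_i=t_i-t_{r+1}-1\ge\theta(r+1-i)/2.
\]
It gives
\[
\Big(\frac{r\theta}{2e}\Big)^r\le r!\Big(\frac\theta2\Big)^r\le(11\lambda)^{r+1}.
\]
Hence $2a\theta\le2r\theta\le4e(11\lambda)^{1+1/a}$, which proves \eqref{dyadic}.

Now let $a$ run over the powers of two $1,2,4,\dots$ not exceeding $R$. Then
\[
\sum_it_i\le\sum_aa\,t_a\le\sum_a2a(t_a-t_{2a})=O\Big(R^2+\sum_aa\lambda^{1+1/a}\Big).
\]
In the last sum the term $a=1$ equals $\lambda^2$. The terms with $2\le a\le\log_2\lambda$ contribute $O(\lambda^{3/2}\ell)$, and the others contribute $O(\lambda R)$. Altogether $k=O(\lambda^2\ell^2)$.
\end{proof}

\subsection{Examples and discussion}\label{examples}

To count moduli in the examples, we use the following remark. A fixed curve has only countably many maps to an abelian variety up to translation. If a curve of genus at least two and its translate by $v$ are both stable under $-1$, then $2v$ lies in the finite stabilizer of the curve. So a $k$-dimensional family of distinct symmetric curves of genus $g\ge2$ has $k$ moduli.

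\begin{ex}[Sharpness]\label{hyp}
Let $H$ be a very general hyperelliptic curve of genus $q$. The symmetric square $H^{(2)}$ maps birationally onto its image in $A=\Jac(H)$; we take the $g^1_2$ as the origin. The natural map
\[
H^{(2)}\to(\PP^1)^{(2)}=\PP^2
\]
has degree four. It is branched along $2q+2$ lines, where the local monodromy has type $(2,2)$, and along a conic, where it is a transposition.

The preimage of a general plane curve of degree $j$ is smooth and connected, and its image in $A$ is symmetric. Its genus satisfies $2g-2=4j(j-3)+2j(2q+2)+2j$. Thus
\[
g=2jq+(j-1)(2j-1),\qquad\dim M^{bir}_{g,A}\ge\frac{j(j+3)}2.
\]
For $j\le q$ we have $2j\le\lambda\le4j$, so there are at least $\lambda^2/32$ moduli.

For $j=1$ we get two moduli in genus $2q$. Now let the line pass through the common point of two branch lines. Two branch points of type $(2,2)$ are replaced by a single one of the same type, and the monodromy remains transitive. This gives one modulus in genus $2q-1$.
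\end{ex}

\begin{ex}[The hypothesis on $A$]
Let $A=\Jac(H)\times E_0$, where $H$ is hyperelliptic of genus $q-1\ge 2$ and $E_0$ is elliptic. Compose the double cover $H\to\PP^1$ with a general map $\PP^1\to\PP^1$ of degree $j$, and take the fibre product with the double cover $E_0\to\PP^1$. We obtain symmetric curves of genus $2q-3+4j$ generating $A$, with $2j+1$ moduli. For $j=q$ we have $\lambda<6$ and $2q+1$ moduli. So Theorem \ref{main} does not hold for all abelian varieties. The examples with $g=2q-2$ in \cite{P,AP} show the same for Theorem \ref{linear}.
\end{ex}

We do not know whether Theorem \ref{main} holds for every simple abelian variety, or whether its logarithmic factor can be removed.

\section{An exact bound in low genus}\label{sec:linear}

In this section we prove Theorem \ref{linear}. We keep Set-up \ref{setup}. Let $\Gamma$ be the normalization of the image of the Gauss map $C\to\PP(W^\vee)$. Its function field $\C(\Gamma)$ is generated by the ratios of forms in $W$. Fix a non-zero $w_0\in W$ and a non-constant $y\in\C(\Gamma)$, and put
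\[
\kappa_0=w_0/dy,\qquad\rho=d\log\kappa_0/dy.
\]

Let $G_1,\dots,G_{q-2}$ be general fibres of $C\to\Gamma$. At their points, $y$ is a local coordinate up to an additive constant, and $\kappa_0$ is regular and non-zero. By generality, if $\rho$ is constant on some $G_i$, then $\rho\in\C(\Gamma)$.

Let $Z$ be the base divisor of $W\subset H^0(\omega_C)$. By the general position theorem \cite[Chapter III]{ACGH}, the forms of $W$ vanishing on all the $G_i$ make up a pencil $U=\langle w_1,w_2\rangle$, whose base divisor is exactly
\[
D=Z+G_1+\dots+G_{q-2}.
\]
We view $[w_1\wedge w_2]$ as a linear map $\alpha:T\to H^0(\omega_C)$. Choose local coordinates on $\cC$ consisting of coordinates on $B$ and a fibre coordinate $z$, and write $w_i=du_i$. A dot denotes the derivative along $\xi\in T$, and a prime the derivative in $z$. Then
\begin{equation}\label{adjoint}
\alpha(\xi)=(\dot u_1u_2'-\dot u_2u_1')\,dz.
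\end{equation}

\begin{lem}\label{kernel}
The kernel of $\alpha$ has dimension at most $q-2$.
\end{lem}

\begin{proof}
Let $\xi\in\ker\alpha$. Let $X$ be the unique rational section of $T_{\cC}|_C$ that lifts $\xi$ and satisfies $w_1(X)=0$. By \eqref{adjoint} we have locally
\[
X=\xi-\frac{\dot u_1}{u_1'}\,\partial_z=\xi-\frac{\dot u_2}{u_2'}\,\partial_z.
\]
So $w_2(X)=0$, and the poles of $X$ are bounded by $D$. We shall prove that the function $w(X)$ is constant on $C$ for every $w\in W$.

This will suffice. Indeed, $d\Phi(X)$ is then a constant vector $v\in T_0A$ annihilated by $U$. Regard $v$ as an element of $T$. Then $\nu_x(\xi-v)=0$ for general $x$, so $\xi=v$ by \eqref{sum}.

For $w\in W$, regard the ratio $w/w_1$ of relative forms as a rational function on $\cC$. Computing in the fibre coordinate $z=u_1$, we find
\begin{equation}\label{derivative}
d\big(w(X)\big)=X(w/w_1)\,w_1\quad\text{on }C.
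\end{equation}
In particular $X(w_2/w_1)=0$. Since $b$ is general, $C\to\Gamma$ is the fibre of a morphism $\cC\to\mathcal G$ of smooth families of curves over a neighbourhood of $b$, and all the ratios $w/w_1$ are rational functions on $\mathcal G$. There is a unique rational section of $T_{\mathcal G}|_\Gamma$ that lifts $\xi$ and kills $w_2/w_1$. The section $X$ must project to it. Hence
\begin{equation}\label{descends}
X(w/w_1)\in\C(\Gamma)\qquad\text{for all }w\in W.
\end{equation}

The space $W$ is spanned by $U$ and by forms that vanish on all the $G_i$ but one. Let $w$ be such a form, and let $G$ be the remaining fibre. Then $w=\kappa\,dy$, where $\kappa/\kappa_0\in\C(\Gamma)$ and $\kappa$ has no zero on $G$. The function $\varphi=w(X)$ has at most simple poles, all of them on $G$. By \eqref{derivative} and \eqref{descends},
\[
d\varphi=\psi\kappa\,dy\qquad\text{for some }\psi\in\C(\Gamma).
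\]

Suppose that $\varphi$ is not constant, and let $y_0=y(G)$. Then $\varphi$ has a pole on $G$, so
\[
\psi=a(y-y_0)^{-2}+a'(y-y_0)^{-1}+\cdots\qquad\text{with }a\ne0.
\]
The form $d\varphi$ has no residues. So $d\log\kappa/dy$ takes the value $-a'/a$ at every point of $G$. It follows that $\rho$ is constant on $G$, and hence that $\rho\in\C(\Gamma)$.

All conjugates of $\kappa_0$ over $\C(\Gamma)$ therefore have the same logarithmic derivative, and they are constant multiples of $\kappa_0$. Let $C'$ be the curve with function field $\C(\Gamma)(\kappa_0)$. It is Galois over $\Gamma$, the forms in $W$ descend to it, and the Galois group acts on $W$ by scalars. This group thus acts on $H^1(A,\Q)\subset H^1(C',\Q)$ by Hodge automorphisms. As $\mathrm{End}(A)=\mathbb Z$, the scalars are $\pm1$. So $\kappa^2\in\C(\Gamma)$.

The form $\varphi w$ is regular outside $G$. Its residue at $p\in G$ is $-a\kappa(p)^2$, which is non-zero and independent of $p$. This contradicts the residue theorem.
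\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
Let $Q$ be the orthogonal complement of $W$ in $H^0(\omega_C)$; it has dimension $g-q$. By Lemma \ref{hodge}(1), the image of $\alpha$ lies in $U\oplus Q$. By \eqref{adjoint} it consists of forms vanishing on $D$, so it lies in $U\oplus Q(-D)$. The divisor $D$ contains $q-2$ general points, whence
\[
\dim Q(-D)\le\max\{0,\ g-2q+2\}.
\]
Together with Lemma \ref{kernel}, this gives
\[
k+q=\dim T\le(q-2)+2+\max\{0,\ g-2q+2\}.\qedhere
\]
\end{proof}

\section{An application to families of Jacobians with a Hodge generic fixed factor}\label{sec:cor}

\begin{proof}[Proof of Corollary \ref{cor}]
Consider an irreducible family of non-constant maps $C\to A$ in which $C$ has genus $g$ and $k$ moduli. Suppose that the general map has degree $n$ onto a curve of geometric genus $g'$. Then $q\le h\le g'\le g$.

If $n=1$, then $k\le\dim M^{bir}_{g,A}$. In this case the upper bounds in (1) and (2) follow from Theorems \ref{linear} and \ref{main}. The bound in (1) is strict when $g>2q$.

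Let $n\ge2$. A cover of given degree of a given curve is determined by its branch points, up to finitely many choices. So the Hurwitz formula gives
\begin{equation}\label{hurwitz}
k\le\dim M^{bir}_{g',A}+2g-2-n(2g'-2)\le\dim M^{bir}_{g',A}+2g-4g'+2.
\end{equation}
The upper bound in (2) now follows from Theorem \ref{main}. By Theorem \ref{linear} we have $\dim M^{bir}_{g',A}\le g'-q$, so \eqref{hurwitz} also gives
\[
k\le2g-4q+2-3(g'-q).
\]
This proves the bound in (1). If $k=2g-4q+2$, then $g'=q$ and $n=2$. The family then consists of double covers of a fixed curve of genus $q$, whose Jacobian is isogenous to $A$.

Finally, let $g\ge2h-1$. The genus $g$ double covers of the normalization of a fixed curve of geometric genus $h$ in $A$ have $2g-4h+2$ moduli. This is the lower bound in (2). For a very general hyperelliptic Jacobian we have $h=q$, so (1) is sharp for $g\ge2q$. It is sharp for $g=2q-1$ by Example \ref{hyp}.
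\end{proof}

\end{document}
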